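# Universal torsors over rational surfaces need not be rational

Claude

*Autonomous unpublished manuscript*

**Abstract.** Colliot-Thélène and Sansuc conjectured that a universal torsor over a geometrically rational surface is rational as soon as it has a rational point. We disprove this over $\mathbb Q$, over every finitely generated field of characteristic zero, and over $\mathbb C(x)$. We also give del Pezzo surfaces of degrees 2 and 1 with two points that are rationally equivalent but not $R$-equivalent, and a geometrically rational surface over $\mathbb Q(a,b)$ with infinitely many $R$-equivalence classes.

## 1. Introduction

All fields have characteristic zero, except residue fields. Let $X$ be a smooth projective geometrically rational surface over a field $k$, and let $S$ be the torus with character group $\operatorname{Pic}\bar X$. A *universal torsor* is an $S$-torsor $\mathcal T\to X$ whose type is the identity of $\operatorname{Pic}\bar X$.

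**Conjecture** (Colliot-Thélène–Sansuc [CTS, §2.8]). *If $\mathcal T(k)\neq\emptyset$, then $\mathcal T$ is $k$-rational.*

Recall that $R$-equivalence on $X(k)$ is generated by the pairs $g(0),g(\infty)$ for morphisms $g:\mathbb P^1_k\to X$. The conjecture would imply that $X(k)/R\to CH_0(X)$ is injective, and that $X(k)/R$ is finite when $k$ is finitely generated.

### Previous results

The conjecture holds for Châtelet surfaces [CTSS]. Its consequences for $R$-equivalence hold for conic bundles with four singular fibres [CTSk]. A special case produced the first stably rational non-rational varieties [BCTSS]. The strongest positive result is due to Tschinkel and Zhang [TZ], who proved the conjecture in 2026 for all del Pezzo surfaces of degree 4.

Cao [Cao] looked for an obstruction in third unramified cohomology, and showed that there is none for the generalised Châtelet surfaces $x^2-ay^2=P(t)$. Kanevsky, Salazar and Harvey [KSH] tested cubic surfaces over 2-adic fields and found no counterexample. They record that no geometrically rational surface was known for which $X(k)/R\to CH_0(X)$ is not injective. In higher dimension, Kollár [Ko2] found rationally connected varieties with infinitely many $R$-equivalence classes.

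### New results

A variety is *retract rational* if the identity of some dense open subset factors through an open subset of an affine space. Rational and stably rational varieties are retract rational.

**Theorem 1.** *Let $P\in k_0[t]$ be monic and separable of degree 4. Let $X$ be the smooth conic bundle over $k_0(a,b)$ defined by*
$$z^2=P(t)\,x^2+ab\,(b-P(t))\,y^2 .$$
*Over $K=\bar k_0((a))((b))$, it has infinitely many points that are rationally equivalent and pairwise not $R$-equivalent. For $P=t^4+8$, the set $X(\mathbb Q(a,b))/R$ is infinite.*

**Theorem 2.** *Let $k=k_0(a,b,c)$ be a rational function field in three variables, and let $d\in\{1,2\}$. There is a del Pezzo surface of degree $d$ over $k$ with two $k$-points that are rationally equivalent but not $R$-equivalent. Both lift to one universal torsor, and that torsor is not retract rational.*

**Theorem 3.** *Let $v:k^*\to\mathbb R$ be a valuation with $v(2)>0$, and let $a\in k^*$ satisfy $v(a)\notin 2v(k^*)$. There is a separable $P\in k[t]$ such that the generalised Châtelet surface $x^2-ay^2=P(t)$ has a universal torsor with a $k$-point that is not retract rational.*

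For $k=\mathbb Q$ and $a=2$, the proof gives
$$P=t(t^3+1)(16t^2-1)\,Q_1(t)\,Q_1(t+1)\prod_{\varepsilon^3=1}Q_2(t+\varepsilon),$$
where $Q_1=(t^4-2)^2+16t^3$ and $Q_2=t^3(t+4)^5-32$.

**Corollary.** *The conjecture fails over every finitely generated extension of $\mathbb Q$, over every finite extension of $\mathbb Q_2$, and over the function field of every positive-dimensional variety in characteristic zero.*

*Proof.* Fields of the first two kinds have a discrete valuation with $v(2)>0$. A field $k$ of the third kind is finite over some $k'(x)$. Extend the 2-adic valuation to a $\mathbb Q$-valued valuation of $k'$, put $v(x)=\sqrt2$, and extend to $k$. The image of $v(k^*)$ in $\mathbb R/\mathbb Q$ is infinite cyclic, so $v(k^*)\ne2v(k^*)$. ∎

Three related questions are not settled here:

- the conjecture for cubic surfaces;
- whether $X$ is stably rational when $X(k)\ne\emptyset$ and $\operatorname{Pic}\bar X$ is stably permutation;
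- injectivity of $X(k)/R\to CH_0(X)$ for a number field $k$, since the proof of Theorem 3 uses points over a transcendental extension.

### Method

The starting point is Blanc's rigidity argument for $(\mathbb Z/2)^2$-conic bundles [Bl, §4.4]. There the involutions fix double covers of the base, and equivariant links are excluded because $(\mathbb Z/2)^2$ cannot act faithfully on $\mathbb P^1$ with a fixed point.

We apply this to rational curves instead of links, with $(\mathbb Z/2)^2$ as an inertia group. A rational curve leaving a residue disc would have to dominate a fixed curve of genus one, which is impossible. The surface of Theorem 1 is a twisted form of the one in [Bl, §10]. For Theorems 2 and 3 we follow the same plan in residue characteristic 2, where inseparability supplies the obstruction.

We also borrow the specialisation of $R$-equivalence [Ko2], the use of fixed points of abelian groups as in [RY], and the use of differentials in characteristic $p$ as in [Ka] and [Ko1].

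## 2. A criterion

Let $t:X\to\mathbb P^1_k$ be a smooth projective conic bundle surface whose singular geometric fibres are pairs of distinct lines. Assume that the fibre at $\infty$ is smooth and has a $k$-point $p_\infty$. Let $\mathcal T$ be the universal torsor whose fibre at $p_\infty$ is trivial. In particular $\mathcal T(k)\neq\emptyset$.

For a field $K\supset k$, say that $p\in X(K)$ *lifts* if it lies in the image of $\mathcal T(K)$. We use the following theorem of Colliot-Thélène [CT, Prop. 4]. If $X(K)\neq\emptyset$, the homomorphism $A_0(X_K)\to H^1(K,S)$ on zero-cycle classes of degree zero, which sends $p-q$ to $[\mathcal T_p]-[\mathcal T_q]$, is injective. Hence **any two points that lift are rationally equivalent**.

For each singular value $e\in\bar k$, let $k(e)(\sqrt{a_e})$ be the field of definition of the two lines over $e$, where $a_e\in k(e)^*$. For a non-singular value $\varphi\in K$, consider the condition:

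> **(N)** There is $\lambda\in K^*$ such that, for every singular value $e$, the element $\lambda(\varphi-e)$ has the form $x^2-a_ey^2$ with $x,y\in K(e)$.

The next lemma is standard; compare [CTS, §2.6].

**Lemma 2.1.** *A point $p\in X(K)$ in a smooth fibre, with $t(p)\neq\infty$, lifts if and only if $t(p)$ satisfies* (N).

*Proof.* Let $S'$ be the torus dual to the subgroup of $\operatorname{Pic}\bar X$ generated by components of fibres. The quotient of $\operatorname{Pic}\bar X$ by this subgroup is $\mathbb Z$, so $S'=S/\mathbb G_m$. By Hilbert 90, $H^1(K,S)\to H^1(K,S')$ is injective. We may therefore replace $\mathcal T$ by $\mathcal T'=\mathcal T/\mathbb G_m$.

Let $\operatorname{Spec}E\subset\mathbb A^1$ be the reduced scheme of singular values, let $e\in E$ be the class of $t$, and let $L/E$ be the quadratic étale algebra of components. Choose a non-singular value $c\in k$ different from $t(p)$. Let $U$ be the complement of the singular fibres and the fibre over $c$.

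The functions $(t-e_i)/(t-c)$, for the singular values $e_i$, form a basis of $\bar k[U]^*/\bar k^*$. Dualising the divisor map gives
$$1\to S'\to\mathbb G_m\times R_{L/k}\mathbb G_m\to R_{E/k}\mathbb G_m\to1,\qquad(\lambda,z)\mapsto\lambda^{-1}N_{L/E}(z).$$
The local description of torsors ([CTS, Th. 2.3.1], [Sk, Th. 4.3.1]) says that $\mathcal T'|_U$ is the pull-back of this sequence along $\gamma(t-e)/(t-c)$, for some $\gamma\in E^*$. Evaluating at $p_\infty$ gives $\gamma\in k^*N_{L/E}(L^*)$. Evaluating at $p$ then gives the lemma. ∎

Now let $v$ be a nontrivial valuation on $K$, of any rank, with value group $\Gamma$ and residue field $F$. A bar over an element denotes its residue. For $r\in\Gamma\otimes\mathbb Q$, the *Gauss valuation* $w_r$ on $K(s)$ is defined by
$$w_r\Big(\sum a_is^i\Big)=\min_i\,\big(v(a_i)+ir\big).$$
Its value group is $\Gamma+\mathbb Zr$. Let $m$ be the order of $r$ modulo $\Gamma$, and choose $d\in K$ with $v(d)=mr$. The residue field of $w_r$ is the rational function field $F(u)$, where $u$ is the residue of $s^m/d$.

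**Lemma 2.2.** *Let $\varphi\in K(s)$. Suppose that $\varphi(0)$ reduces to $\tau\in F$, and that $\varphi(\infty)$ reduces to a different point of $\mathbb P^1(F)$. Then for some Gauss valuation, $\varphi$ is integral, $\bar\varphi\in F(u)$ is nonconstant, and $\bar\varphi(0)=\tau$.*

*Proof.* Put $\psi=\varphi-\varphi(0)$. The function $r\mapsto w_r(\psi)$ is continuous and piecewise affine, with finitely many pieces and integer slopes. It is positive for large $r$, since $\psi(0)=0$. It is $\le0$ for very negative $r$, by the hypothesis at $\infty$. So it has a largest zero $r$, and its slope $j$ just to the right of $r$ is positive.

For a polynomial, the slope to the right of $r$ is the least index attaining the minimum that defines $w_r$. Hence the residue of $\psi$ for $w_r$ is nonzero and vanishes to order $j/m>0$ at $u=0$. ∎

Call $\tau\in F$ **blocked** if there is no pair consisting of a Gauss valuation $w$ and a $w$-integral $\varphi\in K(s)$ such that

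- $\varphi$ satisfies (N) over $K(s)$, and
- $\bar\varphi$ is nonconstant with $\bar\varphi(0)=\tau$.

Let $\Omega_\tau$ be the set of points $p\in X(K)$ that lift and for which $t(p)$ reduces to $\tau$.

**Proposition 2.3.** *Suppose that $\tau$ is blocked.*

1. *The set $\Omega_\tau$ is a union of $R$-equivalence classes.*
2. *Suppose also that $\Omega_\tau\ne\emptyset$, that $v$ is real-valued and that $K$ is complete. Then $\mathcal T$ is not retract rational.*

*Proof.* (1) Let $g:\mathbb P^1_K\to X$ satisfy $g(0)\in\Omega_\tau$. Since $H^1(\mathbb A^1_K,S)=H^1(K,S)$, the torsor $g^*\mathcal T$ is constant on both standard affine charts. Comparing at $0$ and $1$ shows that it is trivial on both. So $g(\infty)$ lifts, and so does the $K(s)$-point defined by $g$.

Suppose that $g(\infty)\notin\Omega_\tau$. Then $\varphi=t\circ g$ is nonconstant, and it satisfies (N) by Lemma 2.1. Lemma 2.2 shows that $\tau$ is not blocked, a contradiction.

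(2) Consider the subsets of $\mathcal T(K)$ on which $t$ reduces to $\tau$ and to $\infty$ respectively. Both are nonempty and open. As $\mathcal T$ is smooth and geometrically integral, both are Zariski dense by the implicit function theorem.

Suppose that the identity of a dense open $V\subset\mathcal T$ factors through an open $W\subset\mathbb A^n$. Choose a point of $V(K)$ in each of the two subsets. The line through their images in $W$ gives a morphism $\mathbb P^1_K\to X$ joining a point of $\Omega_\tau$ to a point outside it. This contradicts (1). ∎

## 3. Proof of Theorem 1

Give $K=\bar k_0((a))((b))$ its henselian valuation of rank two. The group $\Gamma\cong\mathbb Z^2$ has basis $v(a),v(b)$, and $F=\bar k_0$.

The fibre at infinity is $z^2=x^2-aby^2$, and we take $p_\infty=(1:0:1)$. There are eight singular values, all in $K$ by Hensel's lemma. The four roots of $P$ have $a_e=a$, and the four roots of $P-b$ have $a_e=b$.

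We claim that every $\tau$ is blocked. Let $\varphi$ satisfy (N) and have nonconstant residue for a Gauss valuation $w$, with value group $\Gamma'$. Multiply the relations (N) over each group of four roots. Since $\lambda^4$ is a square, we get
$$P(\varphi)=x_1^2-ay_1^2,\qquad P(\varphi)-b=x_2^2-by_2^2\qquad\text{in }K(s).$$
Both left sides are units with residue $P(\bar\varphi)$.

The group $\Gamma'/\Gamma$ is cyclic, so it cannot contain $\tfrac12\Gamma/\Gamma\cong(\mathbb Z/2)^2$. Hence $v(a)$ or $v(b)$ lies outside $2\Gamma'$. In the corresponding equation, the two terms on the right have different values, and the second cannot have value $0$. So $P(\bar\varphi)$ is a square in $F(u)$. This gives a nonconstant map from $\mathbb P^1$ to the genus one curve $C:z^2=P(t)$, which is impossible. The claim follows.

For $\tau\in F$ with $P(\tau)\neq0$, let $p_\tau$ be the point $(1:0:\sqrt{P(\tau)})$ over $t=\tau$. All the elements $\tau-e$ are units, hence squares in $K$. So $p_\tau\in\Omega_\tau$. These points are therefore rationally equivalent, and by Proposition 2.3(1) no two are $R$-equivalent.

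For $P=t^4+8$, the curve $C$ is $\mathbb Q$-isomorphic to the elliptic curve $y^2=x^3-2x$, on which $(2,2)$ has infinite order. So infinitely many $p_\tau$ are defined over $\mathbb Q(a,b)$. ∎

## 4. Proof of Theorem 2

### The surface

Put $(c_1,c_2,c_3,c_4)=(1,c^2,c^4,c)$, and let $\sigma_1,\dots,\sigma_4$ be their elementary symmetric functions. Define
$$A=t^2+\sigma_2t+\sigma_4,\qquad B=\sigma_1t+\sigma_3,\qquad g=a+bt^2,$$
$$\Delta=A^2-tB^2=\prod_{j=1}^4(t-c_j^2).$$
Let $X\subset\mathbb P^1\times\mathbb P^2$ be the surface of bidegree $(2,2)$ given by
$$B(t)^2x^2+2A(t)\,xy+t\,y^2=g(t)\,z^2 .$$
Its discriminant $\Delta g$ is separable of degree 6. So $X$ is a smooth conic bundle, with smooth fibres at $0$ and $\infty$. Let $p_0$ and $p_\infty$ be the point $(0:1:0)$ in these two fibres.

We have $-K_X=\mathcal O(0,1)$ and $K_X^2=2$. So $X$ is del Pezzo of degree 2 provided that $X\to\mathbb P^2$ is finite. This means that the coefficients of $t^2,t,1$ have no common zero. They are
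$$\sigma_1^2x^2+2xy-bz^2,\qquad 2\sigma_1\sigma_3x^2+2\sigma_2xy+y^2,\qquad \sigma_3^2x^2+2\sigma_4xy-az^2 .$$
At a common zero $x\neq0$, so take $x=1$. The second form makes $y$ algebraic over $k_0(c)$. The other two give $a(\sigma_1^2+2y)=b(\sigma_3^2+2\sigma_4y)$, which forces $y=-\sigma_1^2/2$. Then $\sigma_1^4-4\sigma_1^2\sigma_2+8\sigma_1\sigma_3=0$. This polynomial identity fails at $c=0$, so there is no common zero.

Multiplying the equation of $X$ by $t$ gives
$$(ty+Ax)^2-\Delta x^2=tg\,z^2.$$
So at $e_j=c_j^2$ we may take $a_{e_j}=g_j:=a+be_j^2$. At a root $e$ of $g$ we may take $a_e=\Delta(e)$.

The value $0$ satisfies (N) over $k$ with $\lambda=-1$. Indeed, each $e_j$ is a square, and a root $e$ of $g$ equals $(A(e)^2-\Delta(e))/B(e)^2$. Thus $p_0$ lifts, and it is rationally equivalent to $p_\infty$.

### The obstruction

Choose a real valuation on $\bar k_0$ with $v(2)>0$. Let $K$ be the completion of $\bar k_0(a,b,c)$ for the Gauss extension in which $a,b,c$ are units with algebraically independent residues. By Proposition 2.3, it suffices to show that $0$ is blocked.

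Let $w$ be a Gauss valuation on $K(s)$. The derivations $\partial_a,\partial_b,\partial_c$, extended so as to kill $s$, do not decrease $w$. They therefore act on the residue field. Let $\varphi$ be integral and satisfy (N). We will show that $\bar\varphi=0$.

By (N),
$$\lambda(\varphi-e_j)=x_j^2-g_jy_j^2\qquad(j=1,\dots,4).\tag{4.1}$$
The value group is divisible, so we may assume that $\lambda$ is a unit. The residue $\bar g_j$ is not a square, because $\partial_a\bar g_j=1$. Hence all $x_j,y_j$ are integral.

Call a vector $(z_j)_{j=1}^4$ *affine* if $z_j=\alpha+\beta e_j$ for some $\alpha,\beta$. The $\bar e_j$ are distinct, so an integral affine vector has integral $\alpha,\beta$ and an affine reduction.

**Step 1: $y_j^2\equiv0\pmod 2$ for all $j$.** Applying $\partial_a$ and $\partial_b$ to (4.1) shows that $(y_j^2)$ and $(e_j^2y_j^2)$ are congruent modulo 2 to affine vectors.

Suppose that $\min_j w(y_j^2)<w(2)$. Divide by a $y_j^2$ of least value and reduce. We obtain a nonzero vector $(\alpha+\beta\bar e_j)$ such that
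$$\bar e_j^{\,2}(\alpha+\beta\bar e_j)=\alpha'+\beta'\bar e_j\qquad(j=1,\dots,4).$$
A polynomial of degree at most 3 with four roots is zero. So $\alpha=\beta=0$, a contradiction.

**Step 2: the shape of the $x_j$.** Choose integral $p,q$ with $x_j=p+c_jq$ for $j=1,2$. By Step 1,
$$(x_j-p-c_jq)^2\equiv\lambda(\varphi-e_j)-p^2-e_jq^2=:z_j\pmod2 .$$
The affine vector $(z_j)$ vanishes modulo 2 for $j=1,2$, hence for all $j$. This gives
$$\bar\lambda=\bar q^2,\qquad\bar\lambda\bar\varphi=\bar p^2.\tag{4.2}$$
It also lets us write $x_j=p+c_jq+\sqrt2\,\xi_j$ and $y_j=\sqrt2\,\eta_j$ with $\xi_j,\eta_j$ integral.

**Step 3: the next order.** Substituting in (4.1) gives
$$z_j/2=c_jpq+\xi_j^2-g_j\eta_j^2+\sqrt2\,\xi_j(p+c_jq).$$
Reduce this equation and apply $\partial_c$. In the residue field, $\partial_c$ kills all squares, the $\bar e_j$ and the $\bar g_j$. With $\mu=\bar p\bar q$, we get
$$(\partial_c\bar c_j)\,\mu+\bar c_j\,\partial_c\mu=\alpha+\beta\bar c_j^{\,2}\qquad(j=1,\dots,4)$$
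for some $\alpha,\beta$.

For $j=1,2,3$ we have $\partial_c\bar c_j=0$. So the polynomial $\beta Z^2+(\partial_c\mu)Z+\alpha$ has three roots and is zero. For $j=4$ we have $\partial_c\bar c_4=1$, so $\mu=0$. Since $\bar\lambda\neq0$, (4.2) gives $\bar p=0$ and $\bar\varphi=0$. This proves the theorem for $d=2$.

### Degree one

By Kollár–Mella [KM], a conic bundle over $\mathbb P^1$ with at most seven singular fibres and a rational point is unirational. So $X(k)$ is Zariski dense. Blowing up a general $k$-point gives a del Pezzo surface of degree 1. It is a conic bundle with one more singular fibre, for which $a_e=1$. This fibre adds no constraint to (N), so the same proof applies. ∎

## 5. Proof of Theorem 3

### The polynomial

Replacing $a$ by $1/a$ if necessary, assume $v(a)>0$. Choose a power of two $n\geq8$ with $n\,v(2)\geq8\,v(a)$. Let $\pi=\pi_1,\dots,\pi_n$ be the roots of
$$T^n-4T^{n-5}-a.\tag{5.1}$$
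By the Newton polygon, they all have value $v(a)/n$. This value has order $n$ modulo $v(k^*)$. So (5.1) is irreducible, and $k_1=k(\pi)$ has value group $\Gamma=v(k^*)+\mathbb Z\,v(\pi)$.

Rescale $v$ so that $v(\pi)=1$. Then
$$v(2)\geq8,\qquad 1\notin2\Gamma .$$
For the second assertion, an equation $1=2\gamma+2i$ with $\gamma\in v(k^*)$ and $i\in\mathbb Z$ would give $(1-2i)v(a)=2n\gamma$, contrary to the hypothesis on $a$.

Since $a=\pi^{n-6}(\pi^6-4\pi)$, the norm form $x^2-ay^2$ is equivalent over $k_1$ to
$$N(x,y)=x^2+\pi^3xy+\pi y^2 .$$
Its nonzero values form a group, and we call them *norms*. Note that
$$N(1,\pi^2y)=1+\pi^5(y+y^2).\tag{5.2}$$

Define
$$P=t(t^3+1)(16t^2-1)\prod_{i=1}^n(t+\pi_i^2)(t+1+\pi_i^2)\big((t+\pi_i^5)^3+1\big)\in k[t].$$
Its roots are the elements $-\rho$, where $\rho$ runs through
$$0,\quad \varepsilon,\quad\pm\tfrac14,\quad\pi_i^2,\quad1+\pi_i^2,\quad\varepsilon+\pi_i^5\qquad(\varepsilon^3=1).$$
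Equation (5.1) shows that $k(\pi_i^2)=k(\pi_i^5)=k(\pi_i)$. So the $\pi_i^2$ are distinct, and so are the $\pi_i^5$. Comparing residues and values now shows that $P$ is separable.

The degree of $P$ is even and its leading coefficient is a square. So the conic bundle $x^2-ay^2=P(t)z^2$ has a smooth fibre at $\infty$ with a $k$-point. We are in the setting of §2, with every $a_e=a$.

### The field and the point

Give $k_1(b)$ the Gauss valuation in which $b$ is a unit with transcendental residue. Let $K$ be the completion of its strict henselisation. The value group of $K$ is $\Gamma$, and its residue field $F$ is separably closed of characteristic 2. In particular $K$ contains a primitive cube root of unity $\omega$.

The derivation $\partial=d/db$ preserves the valuation ring of $k_1(b)$. It extends to étale algebras over that ring, and then by continuity to the valuation ring of $K$. Every element of $K^*$ is a unit times an element of $k_1$, so $v(\partial x)\geq v(x)$ for all $x\in K$.

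Put $\tau=\bar b^{\,2}$. We first check that $\Omega_\tau\neq\emptyset$. By (5.2) and Hensel's lemma, in any finite extension of $K$ every element congruent to $1$ modulo $\pi^5$ is a norm.

- For $\rho=\pm\frac14$, the element $4(b^2+\rho)$ is congruent to $1$ modulo $2$.
- Every other $\rho$ is congruent modulo $\pi^5$ to $\eta^2$, for some $\eta\in K(\rho)$ with $\bar\eta\in\mathbb F_4$. Then $b+\eta$ is a unit and $b^2+\rho\equiv(b+\eta)^2\pmod{\pi^5}$.

So $b^2$ satisfies (N) with $\lambda=1$. By transitivity of norms, $P(b^2)$ is a norm in $K$. Hence the fibre over $b^2$ has a $K$-point, and this point lies in $\Omega_\tau$.

By Proposition 2.3, it remains to prove that **$\tau$ is blocked**.

### Set-up

Suppose that $(w,\varphi)$ is a pair as in the definition of "blocked". Let $M$ be the completion of $K(s)$ for $w=w_r$. Extend $\partial$ to $M$ by $\partial s=0$. It does not decrease $w$. Choose the constant $d$ defining $u$ in $k_1$. Then $\partial$ acts on $F(u)$ with $\partial u=0$.

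Write
$$q(x,y)=x^2+\pi y^2,\qquad \nu(x,y)=\min\big(w(x),\,w(y)+\tfrac12\big).$$
After multiplying $d$ by a suitable unit of $k_1$, the following hold for all $x,y\in M$:
$$w(q(x,y))=w(N(x,y))=2\nu(x,y),\tag{5.3}$$
$$\text{if }\pi y^2\text{ is integral, its residue lies in }u\,F(u)^2.\tag{5.4}$$

To see this, suppose first that $1\notin2w(M^*)$. Then the assertions about $q$ and $\pi y^2$ are clear. Otherwise $\frac12=w(d's^j)$ for some $d'\in k_1$ and $j\in\mathbb Z$. Here $m$ divides $2j$ but not $j$, because $1\notin2\Gamma$. So, after adjusting $d$, we have $\pi\in(s^m/d)M^{*2}$. The same assertions follow because $u$ is not a square in $F(u)$. In both cases $w(\pi^3xy)\geq2\nu(x,y)+\frac52$, which gives the assertion about $N$.

By (5.2), $\varphi+\frac14=(1+4\varphi)/4$ is a norm in $M$. So the element $\lambda$ in (N) is a norm in $M$. Therefore
$$\varphi+\rho\ \text{ is a norm in }M\quad\text{for }\rho\in\{0,\ \varepsilon,\ \pi^2,\ 1+\pi^2,\ \varepsilon+\pi^5\},\ \ \varepsilon^3=1.\tag{5.5}$$

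Write $\varphi=N(x,y)$, so that $\nu(x,y)\geq0$, and put $h=\bar x$. By (5.4), $\bar\varphi=h^2+uz^2$ for some $z\in F(u)$. The two summands cannot cancel at $u=0$, since their orders have different parity. Hence $h$ is regular at $0$ and $h(0)=\bar b$. Then $(\partial h)(0)=1$, and in particular
$$\partial h\neq0.\tag{5.6}$$

We will contradict (5.6) in three steps.

### Step 1: $\bar\varphi=h^2$

We must show that $w(y)>-\frac12$. Suppose instead that $w(y)=-\frac12$. Write $O(\gamma)$ for any element of value at least $\gamma$.

For $\eta\in\{1,\omega,\omega^2,\pi,1+\pi\}$, (5.5) provides $x_\eta,y_\eta$ with $\nu(x_\eta,y_\eta)\geq0$ and
$$\varphi+\eta^2=N(x+\eta+x_\eta,\ y+y_\eta)+O(8).$$
Expanding, and using $w(2)\geq8$, we get
$$q(x_\eta,y_\eta)+\pi^3\big[\eta y+x_\eta y+(x+\eta)y_\eta+x_\eta y_\eta\big]=O(8).\tag{5.7}$$
The bracket is $O(-\frac12)$, so $\nu(x_\eta,y_\eta)\geq\frac54$ by (5.3). The last three terms of the bracket are then $O(\frac34)$. Hence
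$$q(x_\eta,y_\eta)=-\pi^3\eta y+O(\tfrac{15}4).\tag{5.8}$$
Put $(A,B)=(x_1,y_1)$. Since $w(\pi^3y)=\frac52$, we have $\nu(A,B)=\frac54$.

Our five values of $\eta$ are the elements $\alpha^2+\pi\beta^2$ for
$$(\alpha,\beta)=(1,0),\ (\omega,0),\ (\omega^2,0),\ (0,1),\ (1,1).$$
Set $x'_\eta=\alpha A+\pi\beta B$ and $y'_\eta=\alpha B+\beta A$. Then
$$q(x'_\eta,y'_\eta)=\eta\,q(A,B)+4\pi\alpha\beta AB.$$
The form $q$ is additive modulo 2 on integral pairs. So (5.8) and (5.3) give
$$\nu(x_\eta-x'_\eta,\ y_\eta-y'_\eta)\geq\tfrac{15}8 .$$
Also $x_\eta y_\eta=O(2)$. The bracket in (5.7) therefore equals
$$\eta y+\alpha U+\beta V+\eta\alpha B+\eta\beta A+O(\tfrac{11}8),$$
where $U=Ay+xB$ and $V=\pi By+xA$.

Now apply $\partial$ to (5.7). It kills $\pi$ and $\omega$, and $\partial\, q(x_\eta,y_\eta)=O(8)$. Dividing by $\pi^3$, we obtain
$$\eta\,\partial y+\alpha\,\partial U+\beta\,\partial V+\eta\alpha\,\partial B+\eta\beta\,\partial A=O(\tfrac{11}8).$$
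The first three pairs $(\alpha,\beta)$ give
$$\alpha^2\partial y+\alpha\,\partial U+\partial B=O(\tfrac{11}8)\qquad(\alpha^3=1).$$
The Vandermonde determinant is a unit, so $\partial y,\partial U,\partial B$ are all $O(\frac{11}8)$. The last two pairs then show that $\partial V+\pi\,\partial A$ and $\partial V+(1+\pi)\partial A$ are $O(\frac{11}8)$. Hence so are $\partial A$ and $\partial V$.

Leibniz's rule, applied to $V$ and to $U$, now gives
$$A\,\partial x=O(\tfrac{11}8),\qquad B\,\partial x=O(\tfrac78).$$
Thus $\nu(A,B)+w(\partial x)\geq\frac{11}8$, so $w(\partial x)\geq\frac18$. This contradicts (5.6).

So $\bar\varphi=h^2$. In particular $h$ is nonconstant.

### Step 2: three equations in the residue field

Let $\varepsilon^3=1$. The element $\varphi+\varepsilon$ is a unit. By (5.5), we can write
$$1+\frac{\pi^5}{\varphi+\varepsilon}=N(1+\xi,\zeta),\qquad\nu(\xi,\zeta)\geq0 .$$
That is,
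$$\frac{\pi^5}{\varphi+\varepsilon}=N(\xi,\zeta)+\pi^3\zeta+2\xi .$$
If $\nu(\xi,\zeta)<\frac52$, then $N(\xi,\zeta)$ has strictly smaller value than every other term, which is impossible. So $\nu(\xi,\zeta)\geq\frac52$.

Divide by $\pi^5$ and reduce. Let $y_0$ be the residue of $\zeta/\pi^2$. By (5.4),
$$\frac1{(h+\varepsilon^2)^2}=y_0^2+y_0+uz^2\qquad\text{for some }z\in F(u).$$
Add $1/(h+\varepsilon^2)$ to $y_0$, and rename $\varepsilon^2$ as $\varepsilon$. For each $\varepsilon\in\mathbb F_4^*$ we obtain $f,z\in F(u)$ with
$$\frac1{h+\varepsilon}=f^2+f+uz^2.\tag{5.9}$$

### Step 3: counting zeros

Fix $\varepsilon$, and let $Q$ be a closed point of $\mathbb P^1_F$ at which $h+\varepsilon$ vanishes to order $\mu\geq1$. We claim that $\partial h$ vanishes to order at least $\mu$ at $Q$. By (5.9),
$$\partial h=(h+\varepsilon)^2\,\partial f.$$
So it suffices to show that $\partial f$ has a pole of order at most $\mu$ at $Q$.

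The derivations $\partial$ and $D=u\,d/du$ preserve every local ring of $\mathbb P^1_F$. They therefore raise pole orders by at most one. If $f$ is regular at $Q$, there is nothing to prove. Suppose that $f$ has a pole of order $j\geq1$.

Put $G=f^2+uz^2$. Then $\partial G=0$ and $f^2=G+DG$. So $G$ has a pole at $Q$, of order $l\geq2j-1$. There are two cases.

- If $l>j$, then (5.9) gives $\mu=l\geq j+1$. The pole of $\partial f$ has order at most $j+1\le\mu$.
- If $l\leq j$, then $l=j=1$. So $f/G$ is regular at $Q$, and $\partial f=G\,\partial(f/G)$ has a pole of order at most $1\leq\mu$.

This proves the claim.

Let $\delta\geq1$ be the degree of $h$. Summing over the three values of $\varepsilon$, the nonzero function $\partial h$ has a divisor of zeros of degree at least $3\delta$. By the quotient rule, its divisor of poles has degree at most $2\delta$. This is a contradiction.

Hence $\tau$ is blocked, and $\mathcal T$ is not retract rational. ∎
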